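# Convergence of the Mullins–Sekerka flow and of the Stefan problem with surface tension for arbitrary initial energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study weak solutions of the Mullins–Sekerka flow and of the Stefan problem with the Gibbs–Thomson law on a large flat torus. For large data, convergence of the Mullins–Sekerka flow was known in the plane, and in dimension three under the assumption that the droplets stay apart. We prove that, in every dimension $n\ge3$, every flat flow of either problem converges to a fixed finite union of equal balls, with a rate. Following the strategy of Brendle and of An, Chan and Ho for Yamabe flows, we deduce this from a Łojasiewicz inequality that remains valid under bubbling. Its modulus at tangent balls is optimal.

## 1. Introduction

The growth of a solid phase $E(t)$ in an undercooled liquid is classically described by the Stefan problem with the Gibbs–Thomson law,
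$$
\partial_t(\kappa\theta+1_E)=\Delta\theta,\qquad \theta=H\quad\text{on }\partial E(t). \tag{1.1}
$$
Here $\theta$ is the undercooling, $\kappa\ge0$ is the heat capacity, and $H$ is the sum of the principal curvatures, positive for balls. The case $\kappa=0$ is the two-phase Mullins–Sekerka flow, the standard model of Ostwald ripening. The energy
$$
F(E,\theta)=P(E)+\frac\kappa2\int\theta^2
$$
decreases along solutions, and the solid is expected to settle into round droplets. On the way, droplets may vanish, merge or pinch off. One therefore works with weak solutions constructed by time discretization, following Luckhaus [16] and Luckhaus and Sturzenhecker [17]; see also [25, 26].

The behavior near spheres is well understood [7, 10, 22]. Convergence is also known for solutions of the Stefan problem that develop no singularities [23]. For weak solutions with large data, Julin, Morini, Ponsiglione and Spadaro [14] proved convergence of the planar Mullins–Sekerka flow; see also [4]. In dimension three, Julin, Morini, Oronzio and Spadaro [13] showed that the flow approaches a union of balls with time-dependent centers. They obtained convergence under the assumption that these balls stay apart. The aim of this paper is to remove that assumption, to treat all dimensions $n\geq 3$, and to include the Stefan problem.

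Our strategy comes from conformal geometry. An, Chan and Ho [3], extending Brendle [6], reduce the convergence of the fractional Yamabe flow at arbitrary energy to a single statement. Along a sequence of almost critical points, with any number of bubbles, the energy excess is bounded by a power greater than one of the gradient. The usual Łojasiewicz–Simon argument [28] can then be run without first excluding bubbles. Related inequalities for the Yamabe functional on domains are proved in [12]. We prove such a statement for (1.1), where the bubbles are spheres that may touch and may be joined by thin necks.

The main difficulty is that the dissipation controls only the $H^1$ norm of an ambient function whose trace is the mean curvature. The quantitative Alexandrov theorems in [8, 9, 11, 15, 21] require a norm of the curvature on the interface itself. In [13] this gap is bridged by Schätzle's density estimate [27]. That estimate needs $\theta\in W^{1,p}$ with $p>n/2$, so it is unavailable for $n\ge4$.

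We use instead the torsion function $u$ of $E$, as in [8, 19, 24, 29]. The square root $Q=(|\nabla u|^2+2u)^{1/2}$ of Weinberger's function is subharmonic and solves a Robin problem. A related identity for graphs appears in [1]. The curvature enters this problem only against the measure $|\nabla u|\,d\mathcal H^{n-1}$, which is bounded in $H^{-1}$ in every dimension. We estimate $Q$ by the truncation method of [5]. The part of the interface where $|\nabla u|$ is small is controlled by a variant of the covering argument of Allard [2] and Michael and Simon [20].

We now fix the setting. Let $M=\mathbb R^n/(R\mathbb Z)^n$, let $E_0\subset M$ have finite perimeter, and let $\theta_0\in L^\infty(M)$. A *flat flow* of (1.1) is a limit of the minimizing movement scheme recalled in Section 2. We write $w=\kappa\theta+1_E$. The closest earlier result is the following.

**Theorem** ([13, Theorem 1.3]). *Let $n=3$, $\kappa=0$, $|E_0|=v$, $P(E_0)\le L$ and $R\ge R_0(v,L)$. Then every flat flow is asymptotic in $L^1$ to a union of disjoint equal balls with time-dependent centers. If the distances between these balls stay bounded away from zero for large times, the flow converges exponentially fast.*

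Our main result needs no assumption on the behavior of the flow.

**Theorem 1.1.** *Let $n\ge3$ and $v,L>0$. There is $R_0=R_0(n,v,L)$ with the following property. Suppose that $R\ge R_0$, $0\le\kappa\le1$, $|E_0|=v$ and $F(E_0,\theta_0)\le L$. For every flat flow of (1.1) there are a constant $\lambda_\infty$ and a union $E_\infty$ of $N\ge0$ disjoint open balls of radius $(n-1)/\lambda_\infty$ such that*
$$
d(t):=\|w(t)-\kappa\lambda_\infty-1_{E_\infty}\|_{-1}\to0\qquad\text{as }t\to\infty .
$$
*More precisely, the following holds for $t\ge1$, with $C$ depending on the flow.*

*(i) If $\kappa=0$, then $N\ge1$, $|E(t)\triangle E_\infty|^2\le Cd(t)$, $P(E(t))\to P(E_\infty)$, and*
$$
d(t)\le\begin{cases}Ce^{-\sqrt t/C},&n=3,\\ Ct^{-1/(n-3)},&n\ge4.\end{cases}
$$
*If no two of the balls touch, then $d(t)\le Ce^{-t/C}$.*

*(ii) If $\kappa>0$, then no two of the balls touch, and*
$$
\int_t^{t+1}\Big(|E(s)\triangle E_\infty|+\|\theta(s)-\lambda_\infty\|_{H^1(M)}^2\Big)ds\to0 .
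$$
*Moreover $d(t)\le Ce^{-t/C}$, unless $N\ge1$ and $\kappa R^n\lambda_\infty=n|E_\infty|$, in which case $d(t)\le C/t$.*

**Remark 1.2.**

1. A lower bound on $R$ is needed, as in [13], because lamellae and cylinders that wrap around the torus are stationary solutions of (1.1). No bound is imposed on the number of droplets or on the topology.
2. If $\kappa R^n$ is large in terms of $L$, the energy bound forces $N=0$, so the solid melts. The range of bounded $\kappa R^n$ contains the stability threshold for a single droplet, cf. [22]. This threshold is the exceptional case in (ii).
3. Appendix B shows that the inequality behind (i) is optimal at tangent balls. We do not claim that the corresponding rates are attained by a flow.

### Notations

| Symbol | Meaning |
|---|---|
| $m$, $\omega$, $K$ | $n-1$, the volume of the unit ball of $\mathbb R^n$, and $\kappa R^n$ |
| $\Sigma$, $\nu$ | reduced boundary and outer unit normal of $E$ |
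| $\sigma$ | $\mathcal H^m$ restricted to $\Sigma$; integrals over $\Sigma$ are taken with respect to $\sigma$ |
| $\Vert g\Vert_{-1}$ | $\Vert\nabla(-\Delta)^{-1}g\Vert_{L^2(M)}$, for $g$ of mean zero |
| $\lambda$, $h$, $\varepsilon$ | the mean of $\theta$ over $M$, the function $\theta-\lambda$, and $\Vert\nabla\theta\Vert_{L^2(M)}$ |
| $\Theta(\varepsilon)$ | $\varepsilon^2\log(1/\varepsilon)$ if $n=3$, and $\varepsilon^{(n-1)/(n-2)}$ if $n\ge4$; $\Theta(0)=0$ |
| $P_N(s)$ | $n(N\omega)^{1/n}s^{m/n}$, the perimeter of $N$ equal balls of total volume $s$ |

## 2. Preliminaries

In this section we define flat flows, state the key proposition, and deduce Theorem 1.1 from it.

Put $e=\int_Mw_0$ and fix a time step $\tau>0$. For $k\ge1$, let $(E_k,\theta_k)$ minimize
$$
F(E,\theta)+\frac1{2\tau}\|w-w_{k-1}\|_{-1}^2\qquad\text{subject to}\qquad\int_Mw=e .
$$
The Euler–Lagrange equations are $w_k-w_{k-1}=\tau\Delta\theta_k$ and $H_{E_k}=\theta_k$. When $\kappa=0$ the functional does not involve $\theta$, and these equations define $\theta_k$; its mean is the Lagrange multiplier. With $\varepsilon_k=\|\nabla\theta_k\|_{L^2}$, comparison with the previous step gives
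$$
F(E_k,\theta_k)+\frac\tau2\varepsilon_k^2\le F(E_{k-1},\theta_{k-1}),\qquad \|w_k-w_{k-1}\|_{-1}=\tau\varepsilon_k. \tag{2.1}
$$

We call $(E,\theta)$ a *Gibbs–Thomson pair* if $\theta\in C^{1,\alpha}(M)$ for some $\alpha>0$, the set $E$ is a $(\Lambda,r_0)$-minimizer of the perimeter for some $\Lambda$ and $r_0$, and $H=\theta$ on $\Sigma$. By the regularity theory in [18, Part III] and Schauder estimates, we may take $E$ open with $\partial E=\overline\Sigma$. The hypersurface $\Sigma$ is of class $C^{3,\alpha}$, and the singular set $\partial E\setminus\Sigma$ is compact with dimension at most $n-8$. None of our quantitative estimates depends on $\Lambda$, $r_0$ or the $C^{1,\alpha}$ norm of $\theta$.

Let $\mathcal C$ be the class of Gibbs–Thomson pairs with $F\le L$ and $\int_Mw=e$. Every $(E_k,\theta_k)$ with $k\ge1$ belongs to $\mathcal C$. Indeed, $\theta_k\in W^{2,p}$ for all $p<\infty$. After minimization in $\theta$, the terms of the functional other than $P(E)$ are Lipschitz in $1_E\in L^1$. For $\kappa=0$, the volume constraint is removed by volume-fixing variations [18, Lemma 17.21].

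A superscript $\tau$ denotes piecewise constant interpolation in time. A *flat flow* is a limit along a sequence $\tau\to0$, in the sense that $w^\tau(t)\to w(t)$ in $H^{-1}$ for every $t$ and $1_{E^\tau}\to1_E$ in $L^1_{\rm loc}([0,\infty)\times M)$. For the existence of such limits see [16, 17, 26]. If $\kappa=0$, then $w(t)=1_{E(t)}$, and the perimeter bound gives convergence in $L^1$ at every time. If $\kappa>0$, then $\theta=(w-1_E)/\kappa$.

By an *equilibrium* we mean a pair $(E_\infty,\lambda_\infty)$ where $\lambda_\infty$ is a constant and $E_\infty$ is a union of $N\ge0$ disjoint open balls of radius $m/\lambda_\infty$. It is *touching* if two of the closed balls meet. It is *degenerate* if $N\ge1$ and $K\lambda_\infty=n|E_\infty|$. We set
$$
\Theta_\infty(\varepsilon)=\varepsilon^2+1_{\rm touching}\,\Theta(\varepsilon)+1_{\rm degenerate}\,\varepsilon^{3/2}.
$$
The following is the counterpart of [3, Proposition 2.1].

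**Proposition 2.1.** *Let $R\ge R_0$, and let $(E_j,\theta_j)\in\mathcal C$ satisfy $\varepsilon_j=\|\nabla\theta_j\|_{L^2}\to0$. Then a subsequence converges in $L^1\times H^1$ to an equilibrium $(E_\infty,\lambda_\infty)$, and along it*
$$
|F(E_j,\theta_j)-F(E_\infty,\lambda_\infty)|\le C\,\Theta_\infty(\varepsilon_j).
$$
*The constant $C$ may depend on the sequence.*

We shall also use that $|E|\le|M|/4$ for all pairs in $\mathcal C$, which is part of Lemma 3.1.

*Proof of Theorem 1.1.* By Helly's theorem we may assume that the energies $F^\tau(t)$ converge for every $t$. Write the limit as $F_\infty+\Gamma(t)$, where $\Gamma$ is nonincreasing and tends to $0$. By (2.1),
$$
\|w(t)-w(s)\|_{-1}^2\le2(t-s)\Gamma(s)\qquad\text{for }s<t. \tag{2.2}
$$

*Step 1: convergence.* Let $\beta=\min\{\frac32,\frac{n-1}{n-2}\}$ and $\phi(s)=s^{2/\beta}$. There is $c>0$ such that every pair in $\mathcal C$ with $|F-F_\infty|\le c$ satisfies
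$$
\varepsilon^2\ge c\,\phi(|F-F_\infty|). \tag{2.3}
$$
Otherwise we find pairs with $F_j\to F_\infty$ and $\varepsilon_j^2<j^{-1}\phi(|F_j-F_\infty|)$. This contradicts Proposition 2.1, because $\Theta_\infty(\varepsilon)\le C\varepsilon^\beta$ for small $\varepsilon$.

Insert (2.3) into (2.1), use the monotonicity of $F^\tau$, and let $\tau\to0$. For all large $s<t$ we obtain
$$
\Gamma(s)-\Gamma(t)\ge\tfrac c2(t-s)\,\phi(\Gamma(t)).
$$
Thus $\Gamma'\le-\frac c2\phi(\Gamma)$ at almost every large time. Since $\Gamma$ is monotone, $\Gamma(t)\le Ct^{-\beta/(2-\beta)}$. We sum (2.2) over the intervals $[2^it,2^{i+1}t]$. As $\beta>1$, this shows that $w(t)$ converges in $H^{-1}$ to some $w_\infty$, with
$$
\|w(t)-w_\infty\|_{-1}\le Ct^{-(\beta-1)/(2-\beta)}. \tag{2.4}
$$

*Step 2: the limit.* By (2.1) and a diagonal choice, there are discrete steps $(E_j,\theta_j)$ with $\varepsilon_j\to0$, $F_j\to F_\infty$ and $w_j\to w_\infty$ in $H^{-1}$. Proposition 2.1 shows that $w_\infty=\kappa\lambda_\infty+1_{E_\infty}$ for an equilibrium of energy $F_\infty$. This equilibrium is determined by $w_\infty$.

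Suppose that $\kappa>0$. Comparison with pairs having the same $w$ shows that $E_j$ minimizes $P(E)+\frac1{2\kappa}\int(w_j-1_E)^2$. Since $w_j\to w_\infty$ in $L^2$, we get
$$
P(E_\infty)\le P(E')+\Big(|\lambda_\infty|+\frac1{2\kappa}\Big)|E'\triangle E_\infty|\qquad\text{for all }E' .
$$
If two balls touched, we could fill the gap between them up to distance $s$ from their common axis. For small $s$ this lowers the perimeter by at least $cs^m$ and adds volume $O(s^{m+2})$. So the equilibrium is not touching.

*Step 3: rates.* Repeat the proof of (2.3) with the additional restriction $\|w-w_\infty\|_{-1}\le c$. The equilibrium produced by Proposition 2.1 is now the one from Step 2, so we may use its modulus $\Theta_\infty$.

If it is neither touching nor degenerate, (2.3) holds with $\phi(s)=s$. Then $\Gamma$ decays exponentially, and so does $d$ by (2.2). If it is touching and $n=3$, then $\kappa=0$ and (2.3) holds with $\phi(s)=s/\log(1/s)$. This gives $\Gamma(t)+d(t)\le Ce^{-\sqrt t/C}$. In the remaining two cases we obtain (2.4), with $\beta=\frac{n-1}{n-2}$ if it is touching and with $\beta=\frac32$ if it is degenerate.

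*Step 4: convergence of the sets.* Let $g=1_{E(t)}-1_{E_\infty}$, with mean $\bar g$. Then $g-\bar g=w-w_\infty-\kappa h$. Mollification at scale $s\in(0,1]$ gives
$$
\|g-\bar g\|_{L^1}\le CLs+Cs^{-1}\|g-\bar g\|_{-1}.
$$
Since $g$ vanishes on half of $M$, we also have $|\bar g|\le C\|g-\bar g\|_{L^1}$. Optimizing in $s$,
$$
|E(t)\triangle E_\infty|^2\le C\big(d(t)+\kappa\|\nabla\theta(t)\|_{L^2}\big).
$$
For $\kappa=0$ this is the estimate in (i). The perimeters converge by lower semicontinuity and $P(E(t))\le P(E_\infty)+\Gamma(t)$. For $\kappa>0$ we have $\int_t^{t+1}\|\nabla\theta\|_{L^2}^2\le2\Gamma(t-1)$ and $K(\lambda-\lambda_\infty)=|E_\infty|-|E(t)|$, and (ii) follows. ∎

The rest of the paper proves Proposition 2.1.

## 3. Blow-up analysis

Let $(E_j,\theta_j)$ be as in Proposition 2.1. We usually omit the index $j$ and always take it large; in particular $\varepsilon\le1$. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $j$, and we use $O(\cdot)$ in the same sense.

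For $Y\in C^1(M;\mathbb R^n)$, the Gibbs–Thomson law reads
$$
\int_\Sigma\operatorname{div}_\Sigma Y=\lambda\int_E\operatorname{div}Y+\int_E\big(\nabla h\cdot Y+h\operatorname{div}Y\big). \tag{3.1}
$$
The Sobolev–Poincaré inequality on $M$ is scale invariant, so
$$
\|h\|_{L^{2n/(n-2)}(M)}\le C(n)\,\varepsilon. \tag{3.2}
$$

**Lemma 3.1.** *There is $C_0=C_0(n,v,L)$ such that, if $R_0$ is large, every pair in $\mathcal C$ satisfies $|E|\le C_0\le|M|/4$. If $\varepsilon\le1$, then also $|\lambda|\le C_0$.*

*Proof.* Let $\lambda_0$ be the mean of $\theta_0$. We have $|E|-v=K(\lambda_0-\lambda)$ and $K\lambda^2,K\lambda_0^2\le2L$. Hence
$$
\big||E|-v\big|\le2\sqrt{2LK}\le2\sqrt{2LR^n}. \tag{3.3}
$$
For large $R$ this gives $|E|\le|M|/2$. The isoperimetric inequality on $M$ then yields $|E|\le C(n)L^{n/m}$.

If $|E|<v/2$, then (3.3) gives $K\ge v^2/(32L)$, and so $|\lambda|\le8L/v$.

Suppose that $|E|\ge v/2$. Let $\rho$ be an even mollifier at scale $\min\{1,v/(8L)\}$, and let $g=\rho*1_E$. Then $\|g-1_E\|_{L^1}\le v/8$, so $|\{g>\frac12\}|\ge v/4$. The mean of $g$ is at most $\frac14$. By the Sobolev–Poincaré inequality, $\int|\nabla g|^2\ge c(n,v)$. The field $Y=-\nabla(\rho*g)$ satisfies $\int_E\operatorname{div}Y=\int|\nabla g|^2$ and $\|Y\|_{C^1}\le C(n,v,L)$. Now (3.1) and (3.2) bound $|\lambda|$. ∎

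The next lemma replaces the density estimates. It allows an error in divergence form in the first variation.

**Lemma 3.2.** *There are $c_1,C_1>0$, depending only on $n$, with the following property. Let $\Sigma$ come from a Gibbs–Thomson pair on a torus of side at least $20$. Let $G:\Sigma\to[0,1]$ be continuous, let $\vartheta=G\sigma$, let $\mu$ be a finite measure, and let $a\ge0$. Assume that*
$$
\Big|\int\operatorname{div}_\Sigma Y\,d\vartheta\Big|\le r\mu(B_r)+r^{n/2}\mu(B_r)^{1/2}+ar^n \tag{3.4}
$$
*for every ball $B_r$ with $r\le1$ and every $Y\in C_c^1(B_r;\mathbb R^n)$ with $|Y|\le r$ and $|DY|\le1$. If $0<\rho\le1$ and $a\rho\le c_1$, then*
$$
\sigma\big(\{x\in\Sigma:\ G(x)=1,\ \vartheta(B_{5\rho}(x))\le c_1\rho^m\}\big)\le C_1\rho\,\mu(M).
$$

*Proof.* Let $x$ belong to this set, and take it as the origin. We claim that
$$
\vartheta(B_{5r})\le C_1\rho\,\mu(B_r)\qquad\text{for some }r\in(0,\rho].
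$$
The lemma then follows from Vitali's covering theorem.

Let $S=\sup_{0<r\le5\rho}r^{-m}\vartheta(B_r)$. Since $x$ is a regular point and $G(x)=1$, the number $S$ is finite and at least the volume of the unit ball of $\mathbb R^m$. If the claim fails, then
$$
\mu(B_r)\le\frac{5^mSr^m}{C_1\rho}\qquad\text{for all }r\le\rho .
$$
Fix a smooth nonincreasing $\varphi$ with $\varphi=1$ on $[0,\frac12]$ and $\varphi=0$ on $[\frac34,\infty)$. Put $I(r)=\int\varphi(|y|/r)\,d\vartheta(y)$. The field $Y=\varphi(|y|/r)\,y$ satisfies $\int\operatorname{div}_\Sigma Y\,d\vartheta\ge mI-rI'$. By (3.4),
$$
-(r^{-m}I)'\le C(n)\Big(\frac S{C_1\rho}+\Big(\frac S{C_1\rho r}\Big)^{1/2}+a\Big).
$$
Integrate from $r$ to $\rho$, and use $\vartheta(B_{r/2})\le I(r)$ and $I(\rho)\le c_1\rho^m$. Radii in $[\rho/2,5\rho]$ contribute at most $2^mc_1$ to $S$. Therefore
$$
S\le C(n)\big(c_1+S/C_1+(S/C_1)^{1/2}\big).
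$$
This is impossible if $c_1$ is small and $C_1$ is large. ∎

By (3.1), hypothesis (3.4) holds with $G=1$, $d\mu=C(n)(|\nabla h|+h^2)1_E\,dx$ and $a=C(n)C_0$. Fix $\rho_0=\rho_0(n,v,L)\le1$ with $a\rho_0\le c_1$. Call $x\in\Sigma$ *light* if $\sigma(B_{5\rho_0}(x))\le c_1\rho_0^m$. Then
$$
\sigma(\{\text{light points}\})\lesssim\varepsilon|E|^{1/2}+\varepsilon^2. \tag{3.5}
$$

**Lemma 3.3.** *If $R_0$ is large, then $\big|mP(E)-n\lambda|E|\big|\lesssim\varepsilon$.*

*Proof.* A $10\rho_0$-separated family of points of $\Sigma$ that are not light has at most $L/(c_1\rho_0^m)$ elements. So all such points lie in this many balls of radius $10\rho_0$. If $R_0$ is large, then for each $l=1,\dots,n$ there is a slab $S_l=\{|x_l-a_l|<1\}\subset M$ that misses these balls. We may also assume $|E|\le|S_l|/2$. By (3.5) and the relative isoperimetric inequality in $S_l$,
$$
\sigma(S_l)+|E\cap S_l|\lesssim\varepsilon .
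$$
Choose smooth periodic functions $Y_l(x_l)$, bounded in $C^1$ independently of $j$, with $Y_l'=1$ outside $S_l$. The field $Y=(Y_1,\dots,Y_n)$ has $DY=I$ outside $\bigcup_lS_l$. Inserting it into (3.1) proves the lemma. ∎

After passing to a subsequence, $E_j\to E_\infty$ in $L^1$ and $\lambda_j\to\lambda_\infty$. Then $\theta_j\to\lambda_\infty$ in $H^1$. We treat the cases $|E_\infty|=0$ and $|E_\infty|>0$ separately.

## 4. The case $|E_\infty|=0$

**Proposition 4.1.** *If $|E_\infty|=0$, then $P(E)+|E|\lesssim\varepsilon^2$.*

*Proof.* By Lemma 3.3, $P(E)\to0$. So every point of $\Sigma$ is light for large $j$. We also have $|E|\lesssim P(E)^{n/m}\lesssim P(E)$. Hence (3.5) gives $P(E)\lesssim\varepsilon P(E)^{1/2}+\varepsilon^2$, which proves the assertion. ∎

## 5. The case $|E_\infty|>0$

The goal of this section is the following quantitative Alexandrov theorem.

**Proposition 5.1.** *If $|E_\infty|>0$, then $\lambda_\infty>0$, and $E_\infty$ is a union of $N\ge1$ disjoint balls of radius $m/\lambda_\infty$. With $r=m/\lambda$,*
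$$
\big||E|-N\omega r^n\big|\lesssim\varepsilon,\qquad\big|P(E)-\lambda|E|-N\omega r^m\big|\lesssim\Theta(\varepsilon).
$$
*If no two balls of $E_\infty$ touch, then $\Theta(\varepsilon)$ can be replaced by $\varepsilon^2$.*

Lemma 3.3 and the isoperimetric inequality give $\lambda_\infty\ge c(n)C_0^{-1/n}$. We dilate the $j$-th pair by the factor $\lambda_j/m$, so that throughout this section
$$
\lambda=m,\qquad H=m+h .
$$
This changes $\varepsilon$ by a factor bounded above and below. The side lengths of the dilated tori converge, and they are at least $20$ if $R_0$ is large. Convergence of functions and sets will refer to their periodic lifts to $\mathbb R^n$.

Let $u\in H_0^1(E)$ solve $-\Delta u=n$, and extend it by zero. Since $|E|$ is bounded and at most $|M|/4$, the standard $L^\infty$ estimate gives $0\le u\lesssim1$. On $E\cup\Sigma$ set
$$
q=|\nabla u|,\qquad Q=\sqrt{q^2+2u},\qquad f=Q-1,\qquad A=D^2u+I .
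$$
If $E$ is a ball, then $A=0$ and $Q$ is its radius. In general $Q>0$ on $E\cup\Sigma$, and on $\Sigma$ we have $Q=q$ and $\nabla u=-q\nu$. Appendix A shows that $Q$ is bounded for each $j$, and that the singular set contributes nothing to the integrations by parts below.

A *test function* is a bounded, locally Lipschitz function $\varphi$ on $E\cup\Sigma$ with $\nabla\varphi\in L^2(E)$. The divergence theorem gives
$$
\int_\Sigma\varphi q=\int_E(n\varphi-\nabla\varphi\cdot\nabla u). \tag{5.1}
$$
Taking $\varphi=1$, $u$ and $|h|$, we obtain
$$
\int_\Sigma q=n|E|,\qquad\int_Eq^2=n\int_Eu\lesssim1,\qquad\int_\Sigma|h|q\lesssim\varepsilon. \tag{5.2}
$$
The Sobolev inequality for the $BV$ functions $\varphi1_E$ and $\varphi^21_E$ yields
$$
\|\varphi\|_{L^{n/m}(E)}\lesssim\int_E|\nabla\varphi|+\int_\Sigma|\varphi|,\qquad\int_E\varphi^2\lesssim\int_E|\nabla\varphi|^2+\int_\Sigma\varphi^2. \tag{5.3}
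$$

**Lemma 5.2.** *The function $D:=\Delta Q$ satisfies $|\nabla Q|^2\le|A|^2\le nQD$ in $E$. On $\Sigma$ we have $A\nu=-\nabla Q$ and $\partial_\nu Q=m-Hq$. For every test function $\varphi$,*
$$
\int_E\nabla f\cdot\nabla\varphi+m\int_\Sigma f\varphi=-\int_ED\,\varphi-\int_\Sigma hq\varphi. \tag{5.4}
$$
*In particular,*
$$
\int_ED=m\big(P(E)-n|E|\big)-\int_\Sigma hq\lesssim\varepsilon. \tag{5.5}
$$

*Proof.* The matrix $A$ is symmetric and trace free. Direct computation gives $Q\nabla Q=A\nabla u$ and $\Delta(Q^2/2)=|A|^2$. The eigenvalues of such a matrix have square at most $\frac mn|A|^2$. Hence $|\nabla Q|^2\le\frac mn|A|^2$ and $QD=|A|^2-|\nabla Q|^2\ge\frac1n|A|^2$.

On $\Sigma$, the identity $Q\nabla Q=A\nabla u$ becomes $\nabla Q=-A\nu$. From $-n=\Delta u=u_{\nu\nu}-Hq$ we get $A\nu\cdot\nu=Hq-m$. Thus $\partial_\nu Q=m-Hq=-mf-hq$, which gives (5.4). Finally, take $\varphi=1$ and use (5.2) and Lemma 3.3. ∎

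We measure errors by
$$
\delta=\int_ED+\varepsilon^2,\qquad\eta=\delta^{m/(m-1)},\qquad X=\int_Ef^2+\int_\Sigma f^2+\eta+\varepsilon^2 .
$$
By (5.5), $\delta\lesssim\varepsilon$. For $0<t\le1$ we use the truncations
$$
f_t=\max\{-t,\min\{f,t\}\},\qquad\gamma_t(s)=\min\{1,(2s/t-1)_+\}.
$$
Level sets are always taken inside $E\cup\Sigma$.

**Lemma 5.3.** *We have $X\lesssim\delta$, and*
$$
T:=\int_{E\cap\{Q>2\}}Q^2+\int_{\Sigma\cap\{Q>2\}}Q^2\lesssim|\{Q>2\}|+\sigma(\{Q>2\})+\varepsilon^2+\eta. \tag{5.6}
$$

*Proof.* Write $W=|\{Q>2\}|$. Let $\zeta$ be smooth and convex, with $\zeta=0$ on $[0,2]$ and $\zeta'=1$ on $[3,\infty)$. Then $\zeta(Q)$ is subharmonic. By Lemma 5.2, (5.1) and (3.2),
$$
\begin{aligned}
\int_E\Delta\zeta(Q)&\le-\int_\Sigma h\zeta'(Q)q
=\int_E\big(\zeta'\,\nabla h\cdot\nabla u+h\zeta''\,\nabla Q\cdot\nabla u-nh\zeta'\big)\\
&\lesssim\varepsilon T^{1/2}+\varepsilon W^{1/n}\delta^{1/2}.
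\end{aligned}
$$
Green's formula with $u$ and with $u^2/2$ gives
$$
\int_\Sigma\zeta(Q)q=\int_E\big(u\Delta\zeta(Q)+n\zeta(Q)\big),\qquad\int_E\zeta(Q)(q^2-nu)=\frac12\int_Eu^2\Delta\zeta(Q).
$$
Since $q^2-nu=Q^2-(n+2)u$ and $u$ is bounded,
$$
\int_\Sigma\zeta(Q)Q+\int_E\zeta(Q)Q^2\le C\int_E\Delta\zeta(Q)+C\int_E\zeta(Q).
$$
The last term is at most $\frac12\int_E\zeta(Q)Q^2+C'W$. Also $\zeta(Q)\ge Q/2$ where $Q\ge6$. Therefore
$$
T\lesssim W+\sigma(\{Q>2\})+\varepsilon T^{1/2}+\varepsilon W^{1/n}\delta^{1/2}.
$$
By Young's inequality the last term is at most $\varepsilon^2+W+\delta^{n/(n-2)}$, and $\delta^{n/(n-2)}\le\eta$. This proves (5.6).

Now put $S=\int_\Sigma f_1^2$. Lemma 5.2 gives $\int_E|\nabla f_1|^2\lesssim\delta$. By (5.3) and (5.6),
$$
\int_Ef^2+\int_\Sigma f^2\lesssim\delta+S.
$$
Since $|f_1|q\le2|f|$, and $q\le2$ where $\nabla f_1\ne0$, identity (5.1) gives
$$
\Big|\int_\Sigma hf_1q\Big|\lesssim\varepsilon\big(\|f\|_{L^2(E)}+\|\nabla f_1\|_{L^2(E)}\big)\lesssim\varepsilon(\delta+S)^{1/2}.
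$$
Taking $\varphi=f_1$ in (5.4), we find $S\lesssim\delta+\varepsilon(\delta+S)^{1/2}$. Hence $S\lesssim\delta$ and $X\lesssim\delta$. ∎

To gain a power of $\delta$ we need a Sobolev inequality on $E$. It holds up to the area
$$
z=\sigma(\{q<\tfrac12\}).
$$

**Lemma 5.4.** *There is $c_0>0$, independent of $j$, with the following property. Let $\gamma$ be a test function with $0\le\gamma\le1$, $\nabla\gamma=0$ almost everywhere on $\{Q>2\}$, and $|\{\gamma>0\}|\le c_0$. Then*
$$
|\{\gamma=1\}|^{m/n}+\sigma(\{\gamma=1\})\lesssim\Big(\int_E|\nabla\gamma|^2\Big)^{m/(m-1)}+z .
$$

*Proof.* Let $k=2m/(m-1)$, $\varphi=\gamma^k$ and $S=\|\varphi\|_{L^{n/m}(E)}$. By (5.1),
$$
\int_\Sigma\varphi\le z+2\int_\Sigma\varphi q\le z+2n\int_E\varphi+4\int_E|\nabla\varphi| .
$$
Since $2k-2=kn/m$, Hölder's inequality gives $\int_E\varphi\le c_0^{1/n}S$ and $\int_E|\nabla\varphi|\le kS^{n/(2m)}\|\nabla\gamma\|_{L^2}$. Together with (5.3),
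$$
S+\int_\Sigma\varphi\lesssim z+c_0^{1/n}S+S^{n/(2m)}\|\nabla\gamma\|_{L^2}.
$$
Choose $c_0$ small and apply Young's inequality with the exponents $2m/n$ and $2m/(m-1)$. ∎

**Lemma 5.5.** *We have $z\lesssim\eta$.*

*Proof.* Fix a smooth $G:[0,\infty)\to[0,1]$ with $G=1$ on $[0,\frac12]$ and $G=0$ on $[\frac34,\infty)$. Let $\vartheta=G(q)\sigma$. Since $\operatorname{div}A=0$, Lemma 5.2 gives, for every $C^1$ field $Y$,
$$
\int_EA:\nabla\big(G'(Q)Y\big)=-\int_\Sigma Y\cdot\nabla^\Sigma G(q)-\int_\Sigma G'(q)(m-Hq)\,Y\cdot\nu .
$$
On the other hand, $\int_\Sigma\operatorname{div}_\Sigma(G(q)Y)=\int_\Sigma HG(q)\,Y\cdot\nu$. Put $G_1(s)=G(s)-sG'(s)$ and $G_2=m(G_1+G')$. Combining the two identities and using the divergence theorem once more, we obtain
$$
\int\operatorname{div}_\Sigma Y\,d\vartheta=\int_EA:\nabla\big(G'(Q)Y\big)+\int_E\operatorname{div}\Big(\big(G_2(Q)+hG_1(Q)\big)Y\Big). \tag{5.7}
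$$
Let
$$
b=(1+D+h^2+|\nabla h|^2)\,1_{E\cap\{Q<3/4\}} .
$$
By Lemma 5.2, the integrands on the right of (5.7) are bounded by $C(b|Y|+b^{1/2}|\nabla Y|)$. So (3.4) holds with $d\mu=Cb\,dx$ and $a=0$. Lemma 5.3 gives $\mu(M)\lesssim\delta$ and $\vartheta(M)\lesssim\delta$.

We may assume $\vartheta(M)>0$. Lemma 3.2 with $\rho=(\vartheta(M)/c_1)^{1/m}$ gives $z\lesssim\delta\,\vartheta(M)^{1/m}$. By Lemma 5.3 we can apply Lemma 5.4 to $\gamma_{1/4}(|f|)$, and this gives $\vartheta(M)\lesssim\eta+z$. Thus $z\lesssim\delta(\eta+z)^{1/m}$. The lemma follows from Young's inequality. ∎

**Lemma 5.6.** *We have $\int_\Sigma|f|\lesssim\varepsilon$ and $X\lesssim\Theta(\varepsilon)$.*

*Proof.* Take $\varphi=f_t$ in (5.4). By (5.2) and (5.5),
$$
\int_E|\nabla f_t|^2+m\int_\Sigma ff_t\lesssim\varepsilon t\qquad\text{for }0<t\le1 .
$$
Dividing by $t$ and letting $t\to0$ proves the first assertion.

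By (5.3) we also have $\int_Ef_t^2\lesssim\varepsilon t$. Hence there is $C_2$ such that $|\{|f|>t/2\}|\le c_0$ for $t\ge C_2\varepsilon$. Apply Lemma 5.4 to $\gamma_t(|f|)$, and use $z\lesssim\eta\lesssim\varepsilon^{m/(m-1)}$. We find
$$
|\{|f|\ge t\}|+\sigma(\{|f|\ge t\})\lesssim(\varepsilon/t)^{m/(m-1)}\qquad\text{for }C_2\varepsilon<t\le1 .
$$
Integrating against $2t\,dt$, and using (5.6) on $\{f>1\}$, we conclude that
$$
X\lesssim\varepsilon^2+\varepsilon^{m/(m-1)}\Big(1+\int_{C_2\varepsilon}^1t^{-1/(m-1)}dt\Big)\lesssim\Theta(\varepsilon).\qquad∎
$$

We next identify the bubbles.

**Lemma 5.7.** *Up to a null set, $E_\infty$ is a union of $N\ge1$ disjoint unit balls $B_1(x_i^\infty)$. Along a subsequence, $u_j\to\sum_i\frac12(1-|x-x_i^\infty|^2)_+$ in $H^1_{\rm loc}$.*

*Proof.* We may assume that $u_j\to u_\infty$ weakly in $H^1_{\rm loc}$ and almost everywhere. The field $u\nabla u$ vanishes on $\Sigma$. So its extension by zero is in $W^{1,1}$, with
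$$
\nabla(u\nabla u)=uA-uI+\nabla u\otimes\nabla u. \tag{5.8}
$$
Here $\int_E|A|\le(n\int_EQ)^{1/2}\delta^{1/2}\to0$. Thus $u_j\nabla u_j$ is precompact in $L^1_{\rm loc}$, and $\nabla u_j\to\nabla u_\infty$ locally in measure on $\{u_\infty>0\}$. The same holds on $\{u_\infty=0\}$, because
$$
\int_{\{u<t\}}q^2=n\int_E\min\{u,t\}\lesssim t\qquad\text{for all }t>0 .
$$
Now $q\le1+|f|$ and $\|f\|_{L^2(E)}\to0$. It follows that $\nabla u_j\to\nabla u_\infty$ in $L^2_{\rm loc}$, and that
$$
|\nabla u_\infty|^2+2u_\infty=1_{E_\infty}\quad\text{almost everywhere}. \tag{5.9}
$$
In particular $u_\infty$ is Lipschitz, and $E_\infty=\{u_\infty>0\}$ up to a null set.

Passing to the limit in (5.8), we find that the Hessian of $u_\infty$ equals $-I$ in the open set $\{u_\infty>0\}$. By (5.9), on each component we have $u_\infty=\frac12(1-|x-x_0|^2)$ for some $x_0$. Since $u_\infty$ vanishes on the boundary of the component, the component is $B_1(x_0)$. ∎

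Let $x_i=x_{i,j}$ be any points converging to $x_i^\infty$. Consider the map $\Psi(x)=x+\nabla u(x)\in M$, whose differential is $A$, and set
$$
g_i=\operatorname{dist}(\Psi,x_i)+|f|,\qquad g=\min_ig_i .
$$
Then $|\nabla g|\le2|A|$, and $g\to0$ in measure on $E$ by Lemma 5.7. For each fixed $t\in(0,1)$, Lemmas 5.4 and 5.5 applied to $\gamma_t(g)$ give
$$
|\{g\ge t\}|^{m/n}+\sigma(\{g\ge t\})\le C_t\,\eta\qquad\text{for large }j. \tag{5.10}
$$
In $B_2(x_i)$ we write $y=x-x_i$ and $V=y+\nabla u$. At points where $g_i<\frac12$,
$$
g_i=|V|+|f|,\qquad|y|\le1+g_i,\qquad\text{and}\quad\big||y|-1\big|\le g_i\ \text{ if }x\in\Sigma. \tag{5.11}
$$

**Lemma 5.8.** *Given $s\in(0,1)$, the points $x_i\to x_i^\infty$ can be chosen so that $\int_{E\cap B_s(x_i)}|V|^2\lesssim X$.*

*Proof.* Start with any choice of the $x_i$. Fix $s'\in(s,1)$ and let $B=B_{s'}(x_i)$. The centers are at mutual distance at least $2-o(1)$. So (5.11) shows that $g\ge(1-s')/2$ on $\Sigma\cap B$, and (5.10) gives $\sigma(B)\lesssim\eta$. Since $|B\setminus E|\to0$, the relative isoperimetric inequality gives $|B\setminus E|\lesssim\eta$.

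Let $\psi=u-\frac12(1-|y|^2)$, so that $\nabla\psi=V$. By (5.1),
$$
\Delta\psi=q\sigma+n1_{B\setminus E}\,dx\qquad\text{in }B .
$$
Since $q\le2+f^2$, this measure has mass $O(X)$. Write $\psi=\psi_0+\psi_1$, with $\psi_0$ harmonic and $\psi_1\in H_0^1(B)$. The maximum principle gives $|\psi_1|\lesssim1$. Testing the equation with $\psi_1$, we get $\|\psi_1\|_{H^1(B)}^2\lesssim X$. By Lemma 5.7, $\psi_0\to0$ in $H^1(B)$.

The function $\psi-y\cdot\nabla\psi+\frac12|\nabla\psi|^2$ equals $\frac12(Q^2-1)$ in $B\cap E$ and $-\frac12$ almost everywhere in $B\setminus E$. Therefore
$$
p_0:=\psi_0-y\cdot\nabla\psi_0+\tfrac12|\nabla\psi_0|^2\qquad\text{satisfies}\qquad\|p_0\|_{L^1(B)}\lesssim X^{1/2}.
$$
We have $\Delta p_0=|\nabla^2\psi_0|^2$. Testing with a cutoff function and using interior estimates for harmonic functions, we get $|\nabla^2\psi_0|\lesssim X^{1/4}$ on each smaller concentric ball.

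Put $y_0=\nabla\psi_0(0)=o(1)$. The function
$$
p_1:=p_0-\tfrac12|\nabla\psi_0-y_0|^2=\psi_0-(y-y_0)\cdot\nabla\psi_0-\tfrac12|y_0|^2
$$
is harmonic. On smaller balls it is $O(X^{1/2})$ in $L^1$, hence in $C^2$. Its gradient is $-\nabla^2\psi_0(y)(y-y_0)$, which vanishes at $y_0$. So
$$
|\nabla^2\psi_0(y)(y-y_0)|\lesssim X^{1/2}|y-y_0|\qquad\text{for }|y|\le\tfrac12(s+s') .
$$
Integration along segments from $y_0$ gives $|\nabla\psi_0-\nabla\psi_0(y_0)|\lesssim X^{1/2}$ on this ball. Finally, replace $x_i$ by $x_i+\nabla\psi_0(y_0)$. This moves $x_i$ by $o(1)$ and replaces $V$ by $\nabla\psi_1+\nabla\psi_0-\nabla\psi_0(y_0)$. ∎

Fix $t_0>0$ so small that
$$
(1-t_0)^2\ge\tfrac34,\qquad s:=t_0+\Big((1+t_0)^2-\frac1{n+2}\Big)^{1/2}<1 .
$$
If the balls of $E_\infty$ do not touch, we also require the balls $B_{1+2t_0}(x_i^\infty)$ to be disjoint. Choose the centers by Lemma 5.8 for this $s$, and define
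$$
\chi_i=1-\gamma_{t_0}(g_i).
$$
These functions have disjoint supports, and $\sum_i\chi_i=1$ on $\{g\le t_0/2\}$. By (5.10) and Lemma 5.2,
$$
\int_E|\nabla\chi_i|\lesssim\delta^{1/2}\eta^{n/(2m)}=\eta,\qquad\int_{E\cap\{g\ge t_0/2\}}(1+q^2)\lesssim X. \tag{5.12}
$$
On the support of $\chi_i$, the quantities $q$, $|y|$ and $|V|$ are at most $2$.

**Lemma 5.9.** *We have $\int_E\chi_i|V|^2\lesssim X$.*

*Proof.* We use an identity of Rellich type. Let $p=\frac12(Q^2-1)$. Then $\nabla p=A\nabla u$, $\nabla V=A$ and $\operatorname{div}V=0$. Hence
$$
\operatorname{div}\big(u|V|^2\nabla u-2upV\big)=|V|^2(q^2-nu)-2p\,V\cdot\nabla u .
$$
Multiply by $\chi_i$ and integrate. There is no boundary term, since $u=0$ on $\Sigma$. Using (5.12) and $|p|\le2|f|$ on the support of $\chi_i$, we obtain
$$
\int_E\chi_i|V|^2(q^2-nu)\lesssim X^{1/2}\Big(\int_E\chi_i|V|^2\Big)^{1/2}+\eta .
$$
Consider a point where $\chi_i>0$. If $u\le\frac1{2(n+2)}$, then $q^2-nu=Q^2-(n+2)u\ge\frac14$. Otherwise $q^2<(1+t_0)^2-\frac1{n+2}$, and so $|y|\le|V|+q<s$. Points of the second kind contribute $O(X)$ by Lemma 5.8. The assertion follows. ∎

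We can now compare the energy of $E$ with the sum of the energies of its bubbles.

**Lemma 5.10.** *We have $\big||E|-N\omega\big|\lesssim\varepsilon$ and $\big|P(E)-m|E|-N\omega\big|\lesssim X$.*

*Proof.* Write $J=P(E)-m|E|$. Green's formula for $u$ and $f$, together with (5.2), gives
$$
\int_EuD+n\int_Ef=\int_\Sigma fq=\int_\Sigma f^2+n|E|-P(E).
$$
We use $uD\ge0$, $f=\frac12(q^2+2u-1)-\frac12f^2$ and $\int_Eq^2=n\int_Eu$. This yields
$$
J\le|E|-\frac n2\int_E(q^2+2u-1)+CX=\frac{n+2}2\int_E(1+q^2-2nu)+CX. \tag{5.13}
$$
Expand $|V|^2=|y|^2+q^2+2y\cdot\nabla u$ and integrate the last term by parts. By (5.12) and Lemma 5.9,
$$
\begin{aligned}
\int_E\chi_i(1+q^2-2nu)&=\int_E\chi_i(1-|y|^2)+\int_E\chi_i|V|^2+2\int_Eu\,y\cdot\nabla\chi_i\\
&\le\int_{\mathbb R^n}(1-|y|^2)_+\,dy+CX=\frac{2\omega}{n+2}+CX .
\end{aligned}
$$
Sum over $i$, and use the second estimate in (5.12) for the rest of $E$. Then (5.13) becomes
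$$
J\le N\omega+CX. \tag{5.14}
$$
By Lemma 3.3, $J=|E|+O(\varepsilon)$. Since $X\lesssim\varepsilon$, we get $|E|\le N\omega+C\varepsilon$.

For the lower bounds, let $v_i=|\{\chi_i=1\}|$. Then $v_i\to\omega$ by Lemma 5.7, and $\sum_iv_i=|E|+O(\eta)$ by (5.10). The function $\chi_i1_E$ is supported in $B_2(x_i)$. So the sharp Euclidean Sobolev inequality in $BV$ and (5.12) give
$$
n\omega^{1/n}v_i^{m/n}\le\int_\Sigma\chi_i+C\eta. \tag{5.15}
$$
By (5.1), (5.10), (5.12) and Lemma 5.6,
$$
\int_\Sigma\chi_i\le\int_\Sigma\chi_iq+\int_\Sigma|f|\le nv_i+C\varepsilon .
$$
Hence $v_i\ge\omega-C\varepsilon$ for every $i$. With the upper bound on $|E|$, this shows that $v_i=\omega+O(\varepsilon)$ and $|E|=N\omega+O(\varepsilon)$.

The left side of (5.15) is therefore $\omega+mv_i+O(\varepsilon^2)$. Summing over $i$ gives $J\ge N\omega-CX$. Together with (5.14), this proves the lemma. ∎

**Lemma 5.11.** *If no two balls of $E_\infty$ touch, then $X\lesssim\varepsilon^2$.*

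*Proof.* By the choice of $t_0$, there is a field $Y$, bounded in $C^1$, with $Y=x-x_i$ on $B_{1+t_0}(x_i)$ for each $i$. By (5.11), these balls contain $\{g<t_0\}$. So (3.1) and (5.10) give
$$
m\big(P(E)-n|E|\big)=\int_E\operatorname{div}(hY)+O(\eta).
$$
Insert this into (5.5), and use (5.1) with $\varphi=h$. We obtain
$$
\int_ED=\int_E\Big(\nabla h\cdot(Y+\nabla u)+h(\operatorname{div}Y-n)\Big)+O(\eta).
$$
On $\{\chi_i=1\}$ we have $Y+\nabla u=V$ and $\operatorname{div}Y=n$. By Lemma 5.9 and (5.12), both $Y+\nabla u$ and $\operatorname{div}Y-n$ are $O(X^{1/2})$ in $L^2(E)$. Since $X\lesssim\delta$,
$$
\delta\lesssim\varepsilon^2+\varepsilon\delta^{1/2}+\delta^{m/(m-1)}.
$$
As $\delta\to0$, it follows that $X\lesssim\delta\lesssim\varepsilon^2$. ∎

After undoing the dilation, Proposition 5.1 follows from Lemmas 5.6, 5.7, 5.10 and 5.11.

## 6. Proof of Proposition 2.1

We return to the original torus. By Sections 3–5, a subsequence converges in $L^1\times H^1$ to an equilibrium. The Poincaré inequality and the constraint $\int_Mw=e$ give
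$$
F(E,\theta)=P(E)+\tfrac12K\lambda^2+O(\varepsilon^2),\qquad K\lambda=e-|E|. \tag{6.1}
$$

Suppose first that $|E_\infty|=0$. Then $\kappa>0$. By (6.1) and Proposition 4.1,
$$
F(E,\theta)=\frac{e^2}{2K}+O(\varepsilon^2)=F(\emptyset,\lambda_\infty)+O(\varepsilon^2).
$$

Suppose now that $|E_\infty|>0$. Put $\Theta_*=\Theta(\varepsilon)$ if the equilibrium is touching, and $\Theta_*=\varepsilon^2$ otherwise. With $r=m/\lambda$, the tangent line of $P_N$ at the point $N\omega r^n$ is $s\mapsto N\omega r^m+\lambda s$. So Proposition 5.1 gives
$$
P(E)=P_N(|E|)+O(\Theta_*),\qquad P_N'(|E|)=\lambda+O(\varepsilon). \tag{6.2}
$$
If $\kappa=0$, then $P_N(|E|)=P_N(v)=P(E_\infty)$, and we are done.

If $\kappa>0$, let $\Phi(s)=P_N(s)+(e-s)^2/(2K)$ and $s_\infty=|E_\infty|$. By (6.1) and (6.2),
$$
F(E,\theta)=\Phi(|E|)+O(\Theta_*),\qquad\Phi'(|E|)=O(\varepsilon).
$$
Moreover,
$$
\Phi(s_\infty)=F(E_\infty,\lambda_\infty),\qquad\Phi'(s_\infty)=0,\qquad\Phi''(s_\infty)=\frac1K-\frac{\lambda_\infty}{ns_\infty},\qquad\Phi'''>0 .
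$$
Taylor's formula near $s_\infty$ gives $|\Phi(s)-\Phi(s_\infty)|\lesssim|\Phi'(s)|^2$ if the equilibrium is not degenerate. If it is degenerate, the same formula gives $|\Phi(s)-\Phi(s_\infty)|\lesssim|\Phi'(s)|^{3/2}$. Taking $s=|E|$ completes the proof of Proposition 2.1, and hence of Theorem 1.1. ∎

## Appendix A. The torsion function near the singular set

We justify the integrations by parts of Section 5. The constants in this appendix may depend on the pair $(E,\theta)$. For $n\le7$ the singular set is empty and there is nothing to prove.

By Schauder theory $u$ is of class $C^3$ up to $\Sigma$, and $q>0$ on $\Sigma$ by Hopf's lemma. The volume density estimates for $(\Lambda,r_0)$-minimizers imply that $u$ is continuous on $M$.

*The function $u$ is Lipschitz.* Let $d_E$ be the distance to $\partial E$. If $x\in E$, every nearest point of $\partial E$ is regular, because its tangent cones are minimizing cones contained in a half-space. The standard comparison for the distance to a hypersurface then gives $\Delta d_E\le\|\theta\|_\infty$ in $E$, in the viscosity sense. Let $k=\|\theta\|_\infty+1$. For large $C$, the function $C(1-e^{-kd_E})$ is a strict supersolution of $-\Delta u=n$. So $u\le Ckd_E$, and interior gradient estimates show that $q$ and $Q$ are bounded.

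*Cutoff functions.* The singular set is compact and $\mathcal H^{n-2}$-null, and $\sigma(B_r)\le Cr^m$. Cover the singular set by finitely many balls with $\sum r_i^{n-2}$ small. This produces Lipschitz functions $0\le\xi_l\le1$ that vanish near the singular set, converge to $1$ elsewhere, and satisfy
$$
\int_M|\nabla\xi_l|^2+\int_\Sigma|\nabla\xi_l|\to0 .
$$

*Integrability.* The pointwise identities of Lemma 5.2 give
$$
\int_E\xi_l^2D=\int_\Sigma\xi_l^2(m-Hq)-2\int_E\xi_l\nabla\xi_l\cdot\nabla Q .
$$
Since $|\nabla Q|^2\le|A|^2\le nQD$ and $Q$ is bounded, we can absorb the last term. Hence $D\in L^1(E)$ and $A,\nabla Q\in L^2(E)$.

Now let $Z$ be a locally Lipschitz field on $E\cup\Sigma$ with $Z\in L^2(E)$, $\operatorname{div}Z\in L^1(E)$ and $Z\cdot\nu\in L^1(\Sigma)$. Applying the divergence theorem to $\xi_lZ$ and letting $l\to\infty$ gives $\int_E\operatorname{div}Z=\int_\Sigma Z\cdot\nu$. This covers the integrations by parts in Section 5, except for the derivation of (5.7). That identity is first proved for fields vanishing near the singular set, and then applied to $\xi_lY$. The additional terms are bounded by $C\int_\Sigma|\nabla\xi_l|+C\int_E(1+|A|)|\nabla\xi_l|$, which tends to zero.

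## Appendix B. Construction of two balls joined by a neck

We show that the modulus $\Theta$ in (6.2) cannot be improved at tangent balls.

**Proposition B.1.** *On a torus of side at least $20$ there are smooth Gibbs–Thomson pairs with $0<\varepsilon\to0$, converging to two tangent unit balls, such that $P(E)-P_2(|E|)\ge c\,\Theta(\varepsilon)$ for some $c>0$.*

*Proof.* Use coordinates $(x',x_n)\in\mathbb R^m\times\mathbb R$, and let $r=|x'|$. Fix a smooth $\xi$ with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. For small $a>0$ put $b=a^{m-1}-a^m$, and define $\alpha(r)\in(0,\frac\pi2]$ by
$$
\sin\alpha=r+b\,\xi(r)r^{1-m},\qquad a\le r\le1 .
$$
Consider the graph $x_n=\int_a^r\tan\alpha$. It is part of a Delaunay hypersurface for $r\le\frac14$ and part of a unit sphere for $r\ge\frac12$. Close it with the upper hemisphere and reflect it across $\{x_n=0\}$. The result bounds a smooth set $E$, which converges to two tangent unit balls as $a\to0$.

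On the graph, $H=r^{1-m}(r^{m-1}\sin\alpha)'=m+b\,\xi'(r)r^{1-m}$. For small $a$, the part of the graph where $\xi'\ne0$ lies in $\{x_n<\frac14\}$. So $H$ is the trace of
$$
\theta=m+b\,\xi'(r)r^{1-m}\xi(|x_n|),
$$
and $\varepsilon$ is a fixed positive multiple of $b$.

Let $\alpha_0=\arcsin r$. The formulas for the area and volume of a body of revolution give
$$
\frac{P(E)-m|E|-2\omega}{2\,\mathcal H^{m-1}(\mathbb S^{m-1})}=\int_a^{1/2}r^{m-1}\,\frac{1-\cos(\alpha-\alpha_0)}{\cos\alpha}\,dr-\int_0^ar^{m-1}\sqrt{1-r^2}\,dr. \tag{B.1}
$$

If $m=2$, then $1-\cos(\alpha-\alpha_0)\ge cb^2/r^2$ on $[a,\frac14]$. So (B.1) is at least $cb^2\log\frac1{4a}-\frac12a^2$, where $b/a\to1$.

If $m\ge3$, substitute $r=a\rho$ and use Fatou's lemma. The lower limit of $a^{-m}$ times (B.1) is at least
$$
\int_1^\infty\Big(\frac{\rho^{2m-2}}{\sqrt{\rho^{2m-2}-1}}-\rho^{m-1}\Big)d\rho-\frac1m=\frac1m\int_1^\infty\frac{d\rho}{\sqrt{\rho^{2m-2}-1}}>0 .
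$$
The equality follows by differentiating $\rho\sqrt{\rho^{2m-2}-1}-\rho^m$. Here $a^m/b^{m/(m-1)}\to1$.

In both cases $P(E)-m|E|-2\omega\ge c\,\Theta(\varepsilon)$. By concavity, $P_2(|E|)\le2\omega+m|E|$, and the proposition follows. ∎
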